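\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem*{ThmA}{Theorem \ref{main}}
\newtheorem*{ThmB}{Theorem \ref{lift}}
\newtheorem*{ThmC}{Corollary \ref{allbutE8}}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Lf}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Real}{\operatorname{Re}}

\title[The standard $\Lf$-function of $F_4$]{Meromorphic Continuation of the Standard $\Lf$-function of Automorphic Representations of the Exceptional Group of Type $F_4$}
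\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be an automorphic representation of any group of type $F_4$ over a number field. We prove that its standard partial $\Lf$-function, of degree $26$, continues meromorphically to the whole plane, together with all its twists by Hecke characters. No genericity or local hypothesis is made. Of the three types $G_2$, $F_4$, $E_8$ which escape Langlands' method of Eisenstein series, this leaves only $E_8$. We also continue the $\Lf$-functions in Langlands' list for all inner forms. As an application, we show that a tempered $\pi$ whose $\Lf$-function has a pole at $s=1$ originates from a group with classical simple factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of what is known about automorphic representations is read off from the zeros and poles of their $\Lf$-functions. Before this can be done, an Euler product has to be continued beyond its half plane of convergence. For a few groups this first step has been missing for every non-trivial $\Lf$-function.

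Let $G$ be an inner form of a split connected reductive group over a number field $F$, with complex dual group $\cG$. An irreducible automorphic representation $\pi$ of $G(\A)$ has a Satake parameter $c_v(\pi)\subset\cG$ at each place $v$ outside a finite set $S$. A representation $r$ of $\cG$ and a Hecke character $\chi$ then define
\[
\Lf^S(s,\pi,\chi,r)=\prod_{v\notin S}\det\bigl(1-\chi_v(\varpi_v)\,r(c_v(\pi))\,q_v^{-s}\bigr)^{-1}.
\]
Langlands proved convergence for $\Real(s)\gg0$ and conjectured meromorphic continuation. In \cite{La71} he obtained it from the constant terms of Eisenstein series, when $G$ is a Levi subgroup of a larger group and $r$ occurs in the dual nilradical. This provides a non-trivial $r$ for every split adjoint simple group except those of type $G_2$, $F_4$ and $E_8$. For $G_2$, the continuation of the $\Lf$-function of degree $7$ is proved for all cuspidal representations in \cite{Se}.

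Our {\bf objective} is the case of $F_4$. Write $\st$ for the $26$-dimensional representation of $F_4(\C)$.

\begin{ThmA}
Let $G$ be any group of type $F_4$ over $F$, let $\pi$ be an irreducible automorphic representation of $G(\A)$ and let $\chi$ be a Hecke character. Then $\Lf^S(s,\pi,\chi,\st)$ has a meromorphic continuation to $\C$.
\end{ThmA}

The group $F_4(\C)$ is the fixed group of an involution $\theta$ of the simply connected group $E_6(\C)$, and the representation of dimension $27$ restricts to $\st\oplus1$. A weak lift of $\pi$ to $E_6$ would therefore reduce the theorem to \cite{La71}. The difficulty is that the twisted trace formula does not produce such a lift. The contribution of $\pi$ might be cancelled by other endoscopic terms, and for exceptional groups there is no classification with which to exclude this.

We do not exclude cancellation. Instead we show that it can only happen when the Satake parameters of $\pi$ also come from a smaller split group, and we continue the $\Lf$-function separately for each group that can intervene.

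\begin{ThmB}
With $\pi$ as above, at least one of the following holds.
\begin{enumerate}
\item $\pi$ has a weak lift to a cuspidal representation of the split adjoint group of type $E_6$.
\item $\pi$ is of \emph{classical origin}: at almost all places, the image of $c_v(\pi)$ in $E_6(\C)$ is the image of the Satake parameter of one cuspidal representation of a split group whose dual is a subgroup of $E_6(\C)$ with only classical simple factors.
\end{enumerate}
\end{ThmB}

Two points need care. Repeated stabilization leads to non-split endoscopic groups, and we remove them by averaging over the adelic points of the adjoint group. Also, the second alternative leads to spin $\Lf$-functions of $GSp_8$ and $GSp_6\times GL_2$, which are not in Langlands' list. We continue these with two more twisted trace formulas. The same arguments apply to inner forms which are not Levi subgroups, and together with \cite{Se} they give the following.

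\begin{ThmC}
Let $G$ be an inner form of a split adjoint simple group, not of type $E_8$, and let $r$ be a non-trivial representation of $\cG$ of least dimension. Then $\Lf^S(s,\pi,\chi,r)$ continues meromorphically for every automorphic $\pi$ and every $\chi$.
\end{ThmC}

As an application, in Section \ref{sec:poles} we study the poles of $\Lf^S(s,\pi,\chi,\st)$. In particular, a tempered $\pi$ for which $\Lf^S(s,\pi,1,\st)$ has a pole at $s=1$ is of classical origin. Our method gives neither an integral representation nor a functional equation, and it does not treat $E_8$ or outer forms.

For globally generic representations, the standard $\Lf$-functions of $G_2$ and $F_4$ were studied by Rankin--Selberg integrals in \cite{Gi} and \cite{GR}, and the spin $\Lf$-function of $GSp_8$ in \cite{BG}. For $G_2$, genericity was removed in \cite{GS,GH,Se}. We know of no earlier result of this kind for $F_4$. The idea of extracting weak lifts from the twisted trace formula by induction, using surjectivity of transfer, is taken from Arthur \cite[\S2.1, \S3.4]{Ar13} and Shin \cite{Shin}, who apply it to classical groups. Triality is used in a similar spirit in \cite{Gan,Ta}. The averaging over the adjoint group goes back to Labesse and Langlands \cite{LL}.

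We rely on the stabilization of the ordinary and twisted trace formulas \cite{Ar03,MW16}. It depends on the weighted fundamental lemma, proved for split groups in \cite{CL} and completed in the recent preprint of Halleck-Dub\'e \cite{HD}.

\section{Preliminaries}

We fix a number field $F$ with adele ring $\A$ and Weil group $W_F$. Hecke characters are not assumed unitary. Script letters $\cG,\cH,\dots$ denote connected complex reductive groups, and $G,H,\dots$ denote the split $F$-groups dual to them. We write $Z(\cG)$ for the center. A \emph{full subgroup} of $\cG$ is a connected reductive subgroup of maximal rank. Representations of Lie algebras are often named by their dimensions.

\subsection{Families}
A \emph{family} in $\cG$ is a collection $c=(c_v)$ of semisimple conjugacy classes, indexed by almost all finite places. Two families are identified if they agree almost everywhere. Homomorphisms of dual groups carry families to families. An irreducible automorphic representation $\pi$ of an inner form of $G$ has a family $c(\pi)$.

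\begin{Def}
A family in $\cG$ is \emph{cuspidal} if it is the family of a cuspidal representation of the split group $G$. It is \emph{quasi-automorphic} if it is the image of a cuspidal family in a full subgroup of $\cG$. If $\cH$ is any connected reductive subgroup of $\cG$, a family in $\cG$ \emph{comes from} $\cH$ if it is the image of a quasi-automorphic family in $\cH$.
\end{Def}

Every automorphic representation is a constituent of a representation induced from a cuspidal one \cite{La79}. Hence automorphic representations of the split group have quasi-automorphic families. A full subgroup of a product is a product of full subgroups, so a family in $\cG_1\times\cG_2$ is quasi-automorphic if and only if both of its components are.

Twisting $\pi$ by the absolute value of an element $\lambda\in X^*(G)\otimes\C$ multiplies $c_v(\pi)$ by the central element $q_v^{-\lambda}$. We call this a \emph{central twist}. It preserves all of the above notions.

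\subsection{Central Morphisms}
A homomorphism $\phi:\cG_1\to\cG_2$ is \emph{central} if its kernel is central and its image contains the derived group of $\cG_2$.

\begin{Lem}\label{central}
Let $\phi$ be central.
\begin{enumerate}
\item $\phi$ carries cuspidal families to cuspidal families, and quasi-automorphic families to quasi-automorphic families.
\item If $\phi$ is surjective and its kernel is a torus, then every quasi-automorphic family in $\cG_2$ is the image of one in $\cG_1$.
\end{enumerate}
\end{Lem}

\begin{proof}
The dual morphism $G_2\to G_1$ induces an isomorphism of adjoint groups, and it is injective in case (2). By the main theorems of \cite{LS}, the pullback to $G_2(\A)$ of a cuspidal representation of $G_1(\A)$ contains a cuspidal representation. In the injective case, every cuspidal representation of $G_2(\A)$ arises in this way. Under pullback, Satake parameters are related by $\phi$. This proves both statements for cuspidal families.

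For (1) in general, apply this to $\cH_1\to\phi(\cH_1)Z(\cG_2)^0$, with $\cH_1$ full in $\cG_1$. For (2), apply it to $\phi^{-1}(\cH_2)\to\cH_2$, with $\cH_2$ full in $\cG_2$.
\end{proof}

\subsection{Twisted Partial $\Lf$-functions}
For a quasi-automorphic family $c$, define $\Lf^S(s,c,\chi,r)$ by the Euler product of the introduction. It converges in a right half plane \cite[\S13]{Bo}. We say that it \emph{continues} if it extends meromorphically to $\C$. This does not depend on $S$.

\begin{Def}
Let $V$ be a representation of a complex semisimple Lie algebra $\fg$. The pair $(\fg,V)$ is \emph{continuable} if $\Lf^S(s,c,\chi,r)$ continues for
\begin{itemize}
\item every $\cG$ with derived Lie algebra $\fg$,
\item every irreducible $r$ whose restriction to $\fg$ occurs in $V$,
\item every quasi-automorphic family $c$ in $\cG$ and every $\chi$.
\end{itemize}
\end{Def}

We will use the following immediate consequence of the definitions throughout.
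\begin{equation}\label{use}
\parbox{0.85\textwidth}{If $c$ comes from $\cH\subset\cG$, and the restriction of $r$ to the derived Lie algebra of $\cH$ is continuable, then $\Lf^S(s,c,\chi,r)$ continues.}
\end{equation}

\begin{Lem}\label{onegroup}
Let $V$ be irreducible. To prove that $(\fg,V)$ is continuable, it suffices to treat one group $\cG'$ with connected center and one representation $r'$ of $\cG'$ extending $V$.
\end{Lem}

\begin{proof}
Let $\cG,r,c,\chi$ be given. Let $\cG''\subset\cG\times\cG'$ consist of the pairs with the same image in the adjoint group. The projection $\cG''\to\cG$ is surjective and its kernel is the torus $Z(\cG')$. So $\cG''$ is connected, and $c$ lifts to a quasi-automorphic family $c''$ by Lemma \ref{central}(2).

The representations $r$ and $r'$ agree on $\fg$. Hence $r(g)=z(g,g')r'(g')$ on $\cG''$, for a character $z$. The morphism $(g,g')\mapsto(g',z(g,g'))$ to $\cG'\times\C^\times$ is central. By Lemma \ref{central}(1) it takes $c''$ to a pair consisting of a quasi-automorphic family $c'$ and the family of a Hecke character $\mu$. Then $\Lf^S(s,c,\chi,r)=\Lf^S(s,c',\chi\mu,r')$.
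\end{proof}

Taking $\cG'$ to be a product shows that summands of $\fg$ which act trivially on $V$ may be ignored. In particular the trivial representation is continuable, by Hecke's theorem.

\subsection{Langlands Pairs}\label{sub:LP}
Let $\cK$ be an adjoint simple group, and grade its Lie algebra $\fk=\bigoplus\fk_i$ by a fundamental coweight. We call $([\fk_0,\fk_0],\fk_1)$ a \emph{Langlands pair}. We need the following ones, for which $n=1$ is allowed in the tensor products.
\[
\begin{array}{l|l@{\qquad\quad}l|l}
\text{pair}&\fk&\text{pair}&\fk\\ \hline
(\fsl_m\oplus\fsl_n,\ m\otimes n)&\fsl_{m+n}&(\fso_7,\ 8)&\mathfrak f_4\\
(\fso_m\oplus\fsl_n,\ m\otimes n)&\fso_{m+2n}&(\fso_{10},\ 16)&\fe_6\\
(\fsp_{2m}\oplus\fsl_n,\ 2m\otimes n)&\fsp_{2m+2n}&(\fe_6,\ 27)&\fe_7\\
(\fsl_n,\ \wedge^2)&\fso_{2n}&(\fe_6\oplus\fsl_2,\ 27\otimes2)&\fe_8\\
&&(\fe_7,\ 56)&\fe_8
\end{array}
\]
Pairs are taken up to isomorphism. Thus the second row includes the triple product $2\otimes2\otim2$ for $\fsl_2^3$, the product $2\otimes2\otimes4$ for $\fsl_2^2\oplus\fsl_4$, and, by triality, a half-spin representation of $\fso_8$ tensored with $\C^2$.

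\subsection{Three Involutions}\label{sub:inv}
Let $\theta$ be the pinned involution of one of the groups $\cG$ below. In the last two rows it acts trivially on $Z(\cG)^0$ and on $GL_2$.

Let $s\theta$ be a semisimple element of $\cG\theta$. Its centralizer in $\cG$ is connected. This follows from Steinberg's theorem \cite{St}, since the derived group of $\cG$ is simply connected and $\theta$ is trivial on $Z(\cG)^0$.

Call $s\theta$ \emph{elliptic} if its fixed algebra in the derived Lie algebra is semisimple. Up to conjugation by $\cG$ and multiplication by $Z(\cG)$, elliptic elements are classified by the nodes of the twisted affine Dynkin diagram, modulo its symmetries \cite[Ch.~8]{Kac}. One class is that of $\theta$. The table gives the fixed algebras of the others, which we call the \emph{secondary} classes.
\[
\begin{array}{l|l|l}
\cG&\cG^\theta&\text{secondary classes}\\ \hline
E_6\ \text{(simply connected)}&F_4&\fsp_8,\quad \fso_7\oplus\fsl_2,\quad \fsl_4\oplus\fsl_2,\quad \fsl_3\oplus\fsl_3\\
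GSpin_{10}&GSpin_9&\fso_7\oplus\fso_3,\quad \fso_5\oplus\fso_5\\
GSpin_8\times GL_2&GSpin_7\times GL_2&\fso_5\oplus\fso_3\oplus\fsl_2
\end{array}
\]

In each row, restriction of virtual representations from $\cG$ to $\cG^\theta$ is surjective. For $F_4$ this follows from
\[
26=27-1,\quad 52=78-26,\quad 273=\wedge^2(26)-52,\quad 1274=\wedge^2(52)-52.
\]
For $GSpin_{2n-1}$ the representation ring is generated by the characters, the exterior powers of the vector representation, and the spin representation, which is the restriction of a half-spin representation. Therefore distinct semisimple classes of $\cG^\theta$ remain distinct in $\cG$.

\subsection{Restrictions of $26$ and $27$}\label{sub:branch}
By the theorem of Borel and de Siebenthal, every proper full subgroup of $F_4$ lies in one whose Lie algebra is in the first three rows below. The last four rows are the secondary classes for $E_6$. Here $\wedge^2_0$ is the primitive part of the exterior square, and $\Ad$ is the adjoint representation of one simple summand.
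\[
\begin{array}{l|l}
\fso_9&26=16+9+1\\
\fsp_6\oplus\fsl_2&26=\wedge_0^2+6\otimes2\\
\fsl_3\oplus\fsl_3&26=3\otimes3+3^*\otimes3^*+\Ad\\ \hline
\fsp_8&27=\wedge^2_0\\
\fso_7\oplus\fsl_2&27=8\otimes2+7+\Ad+1\\
\fsl_4\oplus\fsl_2&27=\Ad+6\otimes2\\
\fsl_3\oplus\fsl_3&27=3\otimes3+3^*\otimes3^*+\Ad+1
\end{array}
\]

The last three rows can be checked as follows. In the fifth and sixth, the automorphism has order $4$. Its square is inner, with fixed algebra $\fso_{10}\oplus\C$ or $\fsl_6\oplus\fsl_2$ respectively. Under these, $27$ is $16+10+1$ or $\wedge^2(6)+6^*\otimes2$, and one restricts further to $\fso_7\oplus\fso_3$ or to $\fso_6\oplus\fsl_2$. In the seventh row the automorphism has order $6$. Its cube is an outer involution whose fixed algebra contains $\fsl_3\oplus\fsl_3$, and so is $\mathfrak f_4$.

\subsection{The Stable Trace Formula}\label{sub:STF}
Let $G'$ be an inner form of $G$. We work modulo the usual central vector group $A^+\subset G'(F_\infty)$.

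For $t\ge0$, let $I^{G'}_t$ be the discrete part of the trace formula, restricted to infinitesimal characters whose imaginary part has norm $t$ \cite[\S3.1]{Ar13}. It is the trace on the corresponding part of the discrete spectrum, plus twisted traces on representations induced from the discrete spectra of proper Levi subgroups. Sorting representations by their families gives $I_t^{G'}=\sum_cI^{G'}_{t,c}$. Similarly the stable part for a split group is $S^G_t=\sum_cS^G_{t,c}$. For a given test function, these sums are finite.

The stabilization reads
\begin{equation}\label{STF}
I^{G'}_{t,c}(f)=\sum_{\fe}\iota(\fe)\,S^{\fe}_{t,c}(f^{\fe}),\qquad \iota(\fe)>0.
\end{equation}
The sum is over the elliptic endoscopic data, and $f^\fe$ is the transfer of $f$, which is zero for all but finitely many $\fe$. See \cite{Ar03}, \cite[Lemma 3.3.1]{Ar13} and \cite[X.8.1]{MW16}.

A datum consists of a semisimple element $s$ and a subgroup $\mathcal E\subset\cG\times W_F$. This subgroup is an extension of $W_F$ by the connected centralizer $\cH$ of $s$. We call the datum \emph{split} if $\mathcal E=\cH\times W_F$. In that case the endoscopic group is $H$, and
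\begin{equation}\label{splitterm}
S^\fe_{t,c}=\sum_{c'\mapsto c}S^H_{t,c'}.
\end{equation}
Exactly one datum has $\cH=\cG$.

Formulas \eqref{STF} and \eqref{splitterm} also hold for a twisted space $\tilde G=G\rtimes\theta$, with $s$ replaced by an element $s\theta\in\cG\theta$ \cite[X.8.1]{MW16}. Following \cite{MW16} we regard $\tilde G$ as a $K$-space, that is, as a finite union of twisted spaces under inner forms of $G$. If $I^{\tilde G}_{t,c}\neq0$, then $c$ is the family of an automorphic representation of one of these inner forms.

\begin{Def}
A family in $\cG$ is \emph{stable} if it is a central twist of a family $c$ such that $S^G_{t,c}\ne0$ for some $t$.
\end{Def}

\section{The Main Theorem}

\begin{Thm}\label{main}
Let $G$ be any group of type $F_4$ over $F$, let $\pi$ be an irreducible automorphic representation of $G(\A)$ and let $\chi$ be a Hecke character. Then $\Lf^S(s,\pi,\chi,\st)$ has a meromorphic continuation to $\C$.
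\end{Thm}

In this section we derive the theorem from four results, which are proved in Sections \ref{sec:inner}--\ref{sec:classical} in the order in which they are stated.

\begin{Thm}[Inner Forms]\label{inner}
Let $\cG$ be any connected reductive group.
\begin{enumerate}
\item Every stable family in $\cG$ is quasi-automorphic.
\item The family of an automorphic representation of any inner form of $G$ is quasi-automorphic.
\item A quasi-automorphic family in $\cG$ is stable, or comes from a proper full subgroup.
\end{enumerate}
\end{Thm}

\begin{Thm}[Twisted Transfer]\label{twisted}
Let $(\cG,\theta)$ be as in \S\ref{sub:inv}. Let $c_0$ be a stable family in $\cG^\theta$, and let $c$ be its image in $\cG$. Then $c$ is quasi-automorphic, or $c$ comes from the centralizer of an element in a secondary class.
\end{Thm}

\begin{Thm}[Langlands Pairs]\label{langlands}
Every Langlands pair is continuable.
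\end{Thm}

\begin{Thm}[Classical Pairs]\label{classical}
The following pairs are continuable.
\begin{enumerate}
\item $(\fsl_n,\Ad)$ and $(\fsp_{2n},\wedge^2_0)$.
\item $(\fsp_4\oplus\fsp_4,\ 4\otimes4)$ and $(\fsp_4\oplus\fsl_2\oplus\fsl_2,\ 4\otimes2\otimes2)$.
\item $(\fso_7\oplus\fsl_2,\ 8\otimes2)$.
\item $(\fso_9,16)$.
\end{enumerate}
\end{Thm}

\begin{proof}[Proof of Theorem \ref{main}]
Every group of type $F_4$ is an inner form of the split one. By Theorem \ref{inner}(2), it suffices to continue $\Lf^S(s,c_0,\chi,\st)$ for a quasi-automorphic family $c_0$ in $F_4(\C)$.

Every summand in the table of \S\ref{sub:branch} is trivial, is a Langlands pair, or appears in Theorem \ref{classical}. So all seven rows of that table are continuable.

If $c_0$ comes from a proper full subgroup, we conclude by \eqref{use} and the first three rows. Otherwise $c_0$ is stable, by Theorem \ref{inner}(3). Let $c$ be its image in $E_6(\C)$, so that
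\begin{equation}\label{factor}
\Lf^S(s,c,\chi,27)=\Lf^S(s,\chi)\,\Lf^S(s,c_0,\chi,\st).
\end{equation}
We apply Theorem \ref{twisted}. If $c$ is quasi-automorphic, the left hand side continues because $(\fe_6,27)$ is a Langlands pair. If $c$ comes from a secondary centralizer, it continues by \eqref{use} and the last four rows. Dividing by the Hecke $\Lf$-function completes the proof.
\end{proof}

\begin{Thm}\label{lift}
Let $\pi$ be as in Theorem \ref{main}, and let $c$ be the image of $c(\pi)$ in the simply connected group $E_6(\C)$. Then $c$ is cuspidal, or $\pi$ is of classical origin. The latter means that $c$ is the image of a cuspidal family in a connected reductive subgroup of $E_6(\C)$ all of whose simple factors are classical.
\end{Thm}

\begin{proof}
By Theorems \ref{inner} and \ref{twisted}, $c$ is the image of a cuspidal family in one of the following: a proper full subgroup of $F_4$, a full subgroup of a secondary centralizer, or a full subgroup of $E_6$. Apart from $E_6$ itself, all of these have only classical simple factors.
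\end{proof}

\begin{Cor}\label{allbutE8}
Let $G$ be an inner form of a split adjoint simple group, not of type $E_8$, and let $r$ be a non-trivial representation of $\cG$ of least dimension. Then $\Lf^S(s,\pi,\chi,r)$ continues meromorphically for every automorphic $\pi$ and every $\chi$.
\end{Cor}

\begin{proof}
By Theorem \ref{inner}(2), the family $c(\pi)$ is quasi-automorphic. For the classical types and for $E_6$ and $E_7$, the representation $r$ gives a Langlands pair. Type $F_4$ is Theorem \ref{main}.

For $G_2$, cuspidal families are covered by the main theorem of \cite{Se}. A proper full subgroup of $G_2$ lies in $SL_3$ or in $SO_4$. There $r$ restricts to $3+3^*+1$ or to $2\otimes2+\Ad$, and both are continuable.
\end{proof}

\section{Inner Forms and Stable Families}\label{sec:inner}

We first remove the non-split data from \eqref{STF}. Let $\cG_{sc}$ be the simply connected cover of the derived group of $\cG$. It is dual to the adjoint group $G'_{ad}$.

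Given a datum $\fe=(s,\mathcal E)$, choose $s_{sc}\in\cG_{sc}$ with the same image as $s$ in the adjoint group. If $h\in\mathcal E$ lies above $w\in W_F$, then $hs_{sc}h^{-1}=a(w)s_{sc}$. This defines a homomorphism $a:W_F\to Z(\cG_{sc})$.

The centralizer of $s_{sc}$ in $\cG_{sc}$ is connected \cite{St}. It follows that $a$ is trivial if and only if $\mathcal E\subset\cH\times W_F$, that is, if and only if $\fe$ is split.

By Langlands' construction, $a$ defines a character $\omega_\fe$ of $G'_{ad}(\A)$ of finite order. If $a\ne1$, then $a$ is non-trivial at infinitely many places where $G'$ is split, and so $\omega_\fe\neq1$.

For $g\in G'_{ad}(\A)$, write $f^g$ for the conjugate of a test function $f$ by $g$. The transformation law of the transfer factor \cite[I.2.7]{MW16} says that, with a suitable choice of sign in the definition of $\omega_\fe$,
\begin{equation}\label{omega}
(f^g)^\fe=\omega_\fe(g)\,f^\fe .
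\end{equation}

\begin{Lem}\label{average}
For each test function $f$ there are elements $g_1=1,g_2,\dots,g_n$ of $G'_{ad}(\A)$ such that, for all $t$ and $c$,
\begin{equation}\label{avg}
\frac1n\sum_{i=1}^nI^{G'}_{t,c}(f^{g_i})=\sum_{\fe\ \mathrm{split}}\iota(\fe)\sum_{c'\mapsto c}S^H_{t,c'}(f^\fe).
\end{equation}
\end{Lem}

\begin{proof}
Only finitely many $\fe$ have $f^\fe\ne0$. Let the $g_i$ represent the cosets of the intersection of the kernels of the corresponding characters $\omega_\fe$. These characters are trivial on the identity component at infinity. So we may assume that the $g_i$ normalize the maximal compact subgroup there, and then each $f^{g_i}$ is a test function.

Apply \eqref{STF} to each $f^{g_i}$ and use \eqref{omega}. Averaging over $i$ kills the terms with $\omega_\fe\ne1$ and leaves the others unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inner}]
We argue by induction on $\dim\cG$.

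(1) We may suppose that $S^G_{t,c}(f)\neq0$. Take $G'=G$ in \eqref{avg}. The term with $\cH=\cG$ is non-zero, so some other term of the identity is non-zero as well.

If it is on the left, then $c$ is the family of an automorphic representation of $G$, and so is quasi-automorphic. If it is on the right, then $c$ is the image of a stable family in a proper full subgroup, and the induction hypothesis applies.

(2) and (3). We prove the following claim.
\begin{quote}
If $\pi$ is an automorphic representation of an inner form $G'$, then $c=c(\pi)$ is stable or comes from a proper full subgroup.
\end{quote}
Together with (1), the claim gives (2). Applied to cuspidal representations of $G$, it gives (3).

A proper Levi subgroup of $G'$ is an inner form of a split group whose dual is a proper full subgroup of $\cG$. Suppose that $c$ is the image of the family of an automorphic representation of such a Levi subgroup. Then the claim follows from the induction hypothesis (2).

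Suppose now that this is not the case. Then $\pi$ is cuspidal. After a central twist, it occurs in the discrete spectrum, with some parameter $t$. By our assumption, proper Levi subgroups contribute nothing to $I^{G'}_{t,c}$. Hence
\[
I^{G'}_{t,c}(f)=\sum_{\pi'}m(\pi')\operatorname{tr}\pi'(f),
\]
where the $\pi'$ are unitary, $m(\pi')\ge0$, and $m(\pi)>0$.

Take $f=h*h^*$ with $\pi(h)\ne0$. Every $f^{g_i}=h^{g_i}*(h^{g_i})^*$ has the same form. So all the terms on the left of \eqref{avg} are non-negative, and the first one is positive. Therefore a term on the right is non-zero, and $c$ is the image of a stable family in a full subgroup $\cH$. If $\cH=\cG$, then $c$ is stable. Otherwise $c$ comes from $\cH$, by (1).
\end{proof}

\section{The Twisted Transfer}\label{sec:twisted}

Let $(\cG,\theta)$ be as in \S\ref{sub:inv}. Let $\tilde G=G\rtimes\theta$ be the twisted space defined by the pinned involution of $G$ dual to $\theta$, taken with the trivial automorphic character.

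In an endoscopic datum for $\tilde G$, the subgroup $\mathcal E$ commutes with $s\theta$ up to a locally trivial cocycle of $W_F$ in $Z(\cG)$. Since $G$ is split, this cocycle is a homomorphism, and so it is trivial. The centralizer $\cH$ of $s\theta$ in $\cG$ is connected, and therefore $\mathcal E=\cH\times W_F$.

Thus all elliptic data are split, and they correspond to the classes listed in \S\ref{sub:inv}. Let $G_0$ be the endoscopic group attached to $\theta$ itself. Its dual is $\cG^\theta$.

The next lemma is the analogue of \cite[Corollary 2.1.2]{Ar13}.

\begin{Lem}\label{onto}
At every place $v$, each test function on $G_0(F_v)$ has the same stable orbital integrals as the transfer of some test function on $\tilde G(F_v)$.
\end{Lem}

\begin{proof}
Write $I(\cdot)$ and $SI(\cdot)$ for the spaces of orbital integrals and of stable orbital integrals. An element is \emph{cuspidal} if all its proper constant terms vanish. We use three facts from \cite[I.4]{MW16}. For $K$-finite functions at archimedean places, see \cite[IV.3]{MW16}.
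\begin{enumerate}
\item[(a)] Let $\tilde M$ be a Levi subspace. Every cuspidal element of $I(\tilde M)$ which is invariant under the Weyl group $W(\tilde M)$ is the constant term of some $f\in I(\tilde G)$. One can choose $f$ so that its constant terms vanish along all other classes of Levi subspaces of the same or smaller semisimple rank.
\item[(b)] Transfer is an isomorphism from $I_{\rm cusp}(\tilde M)$ onto $\bigoplus_{\fe}SI_{\rm cusp}(\fe)^{\operatorname{Aut}(\fe)}$, where $\fe$ runs over the elliptic data of $\tilde M$.
\item[(c)] Transfer commutes with constant terms.
\end{enumerate}

The standard Levi subspaces $\tilde M$ of $\tilde G$ are indexed by the $\theta$-stable sets of simple roots, and so are the standard Levi subgroups $M_0$ of $G_0$. The Weyl group of $G_0$ is the $\theta$-fixed part of the Weyl group of $G$. So this bijection respects conjugacy and identifies $W(\tilde M)$ with $W(M_0)$. Moreover $M_0$ is the elliptic endoscopic group of $\tilde M$ attached to $\theta$, with dual $\cM^\theta$.

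We check that the automorphisms of this datum act trivially on $SI(M_0)$. An automorphism is an element $x\in\cM$ with $x\theta x^{-1}\in Z(\cM)\theta$. Its image in the adjoint group of $\cM$ is fixed by $\theta$. The fixed group of a pinned automorphism of an adjoint group is connected, so $x\in Z(\cM)\cM^\theta$.

Elements of $\cM^\theta$ act trivially. An element of $Z(\cM)$ acts by multiplication by a character, up to a scalar \cite[I.2.6]{MW16}. The character is attached to the Galois coboundary of that element, and this coboundary is trivial because $M$ is split. The scalar is $1$, because transfers are invariant under automorphisms and are not all zero.

It now follows from (b) that $I_{\rm cusp}(\tilde M)\to SI_{\rm cusp}(M_0)$ is surjective. By averaging, it is also surjective on $W(M_0)$-invariants.

Let $0\neq f_0\in SI(G_0)$. Choose $M_0$ of least semisimple rank such that the constant term of $f_0$ along $M_0$ is non-zero, allowing $M_0=G_0$. This constant term is cuspidal and $W(M_0)$-invariant. By (a), (c) and the previous paragraph, we can subtract a transfer from $f_0$ so as to kill it. This does not change the constant terms along the other classes of the same or smaller rank. There are finitely many classes of Levi subgroups, so after finitely many steps we reach $0$.
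\end{proof}

\begin{proof}[Proof of Theorem \ref{twisted}]
The groups $\cG$ and $\cG^\theta$ have the same connected center. After a central twist we may therefore assume that $S^{G_0}_{t,c_0}(f_0)\ne0$ for some factorizable $f_0$. By Lemma \ref{onto}, and by the fundamental lemma at almost all places, $f_0$ is the transfer of a test function $f$ on $\tilde G(\A)$.

By \S\ref{sub:inv}, $c_0$ is the only family in $\cG^\theta$ with image $c$. So the twisted form of \eqref{STF} is
\[
I^{\tilde G}_{t,c}(f)=\iota_0\,S^{G_0}_{t,c_0}(f_0)+\sum_{\fe\ \mathrm{secondary}}\iota(\fe)\sum_{c'\mapsto c}S^H_{t,c'}(f^\fe),\qquad\iota_0>0.
\]
The first term on the right is non-zero, so some other term is non-zero.

If the left hand side is non-zero, then $c$ is the family of an automorphic representation of an inner form of $G$. It is then quasi-automorphic, by Theorem \ref{inner}(2). Otherwise $c$ is the image of a stable family in a secondary centralizer $\cH$. It then comes from $\cH$, by Theorem \ref{inner}(1).
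\end{proof}

\section{Continuation for Langlands Pairs}\label{sec:langlands}

The argument of this section is that of \cite{La71}; see also \cite{Sh}. We give it because we need it for all full subgroups at once.

Let $\cK$ and its grading be as in \S\ref{sub:LP}. Let $\omega$ be the fundamental coweight, and let $\cM$ be its centralizer. Since $\cK$ is adjoint, $Z(\cM)$ is connected.

\begin{Lem}\label{constant}
Let $c$ be a cuspidal family in a full subgroup $\cH\subset\cM$. Let $V\subset\fk_i$ be an irreducible $\cH$-submodule, with $i\geq1$. Then $\Lf^S(s,c,1,V)$ continues.
\end{Lem}

\begin{proof}
We use descending induction on $i$. For large $i$ there is nothing to prove.

The lowest weight $\beta$ of $V$ is a root of $\cK$. Consider the set formed by $\beta$ and the simple roots of $\cH$. It is linearly independent, since $\omega$ vanishes on the roots of $\cH$ and not on $\beta$. No difference of two of its elements is a root of $\cK$. For two simple roots of $\cH$, this holds because the roots of $\cH$ form a closed subsystem. For $\beta$ and a simple root, it holds because $\beta$ is a lowest weight.

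By Dynkin's criterion \cite{Dy}, this set is a base for the roots of a full subgroup $\cK'\subset\cK$. The group $\cH$ is a maximal Levi subgroup of $\cK'$. The corresponding nilradical is $V_1\oplus V_2\oplus\cdots$, where $V_1=V$ and $V_k\subset\fk_{ki}$.

Form the Eisenstein series on the split group $K'$ from a cuspidal representation of $H(\A)$ with family $c$. On a factorizable section which is spherical outside $S$, the intertwining operator in its constant term equals
\[
D(s)=\prod_{k\ge1}\frac{\Lf^S(ks,c,1,V_k)}{\Lf^S(ks+1,c,1,V_k)}
\]
times the product of the local operators at the places of $S$. The global and the local operators are meromorphic, and the local ones are not identically zero. Hence $D(s)$ is meromorphic on $\C$.

The factors with $k\ge2$ continue by induction. So the quotient $\Lf^S(s,c,1,V)/\Lf^S(s+1,c,1,V)$ is meromorphic on $\C$. Starting from the half plane of convergence, this continues $\Lf^S(s,c,1,V)$ to the left, one unit at a time.
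\end{proof}

\begin{proof}[Proof of Theorem \ref{langlands}]
By Lemma \ref{onegroup}, it suffices to treat the group $\cM$ and its representation $\fk_1$. A quasi-automorphic family in $\cM$ is the image of a cuspidal family $c$ in a full subgroup $\cH$.

The coweight $\omega$ is central in $\cH$, so it defines an algebraic character of $H$. Twisting by the composite of this character with $\chi$ replaces $c_v$ by $c_v\,\omega(\chi_v(\varpi_v))$. Since $\omega$ acts on $\fk_1$ with weight $1$, this reduces us to the case $\chi=1$. Now apply Lemma \ref{constant} to each irreducible $\cH$-summand of $\fk_1$.
\end{proof}

\section{Continuation for Classical Pairs}\label{sec:classical}

\subsection{Symplectic Groups}
Cai, Friedberg and Kaplan \cite{CFK} proved that every cuspidal representation of the split group $GSpin_{2n+1}$, generic or not, has a weak lift to an automorphic representation of $GL_{2n}$.

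\begin{Lem}\label{symp}
The inclusion $GSp_{2n}(\C)\subset GL_{2n}(\C)$ carries quasi-automorphic families to quasi-automorphic families.
\end{Lem}

\begin{proof}
A full subgroup of $GSp_{2n}$ consists of tuples $(g_1,\dots,g_k,h_1,\dots,h_l,\lambda)$. Here $g_i\in GSp_{2n_i}$ has similitude factor $\lambda$, and $h_j\in GL_{m_j}$. The standard representation restricts to
\[
\bigoplus_ig_i\ \oplus\ \bigoplus_j\bigl(h_j\oplus\lambda\,{}^th_j^{-1}\bigr).
\]
The inclusion of this subgroup in $\prod GSp_{2n_i}\times\prod GL_{m_j}\times\C^\times$ is central. By Lemma \ref{central}, the components of a cuspidal family are therefore cuspidal. Apply \cite{CFK} to the components $g_i$. Each summand above then gives a quasi-automorphic family in a general linear group. Together they give one in a Levi subgroup of $GL_{2n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}(1) and (2)]
By Lemma \ref{onegroup}, we may work with products of groups $GL_n$ and $GSp_{2n}$.

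If $c$ is quasi-automorphic in $GL_n$, so is its contragredient $c^\vee$. We have
\[
\Lf^S(s,c,\chi,\Ad)=\Lf^S(s,(c,c^\vee),\chi,n\otimes n)\big/\Lf^S(s,\chi),
\]
and the numerator belongs to a Langlands pair.

For $GSp_{2n}$ we have $\wedge^2=\wedge^2_0\oplus\lambda$. The $\Lf$-function of $\wedge^2$ continues, by Lemma \ref{symp} and the Langlands pair $(\fsl_{2n},\wedge^2)$. That of $\lambda$ is a Hecke $\Lf$-function. This proves (1).

For (2), Lemma \ref{symp} replaces each $\fsp_4$ by $\fsl_4$, and both of the resulting pairs are Langlands pairs.
\end{proof}

\subsection{Spin Groups}
Every proper full subalgebra of $\fso_{2n+1}$ lies in a conjugate of $\fso_{2k}\oplus\fso_{2n+1-2k}$, for some $1\le k\le n$. Indeed, the set $I$ of indices $i$ for which the short root $e_i$ is missing is non-empty, because the short roots generate the root system. Since the subsystem is closed, it contains no root $\pm e_i\pm e_j$ with $i\in I$ and $j\notin I$.

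On this subalgebra, the spin representation is the tensor product of the sum of the two half-spin representations of $\fso_{2k}$ with the spin representation of $\fso_{2n+1-2k}$.

\begin{proof}[Proof of Theorem \ref{classical}(3)]
By Lemma \ref{onegroup}, we may take a quasi-automorphic family $c_0$ in $GSpin_7\times GL_2$. We apply Theorem \ref{inner}(3).

Suppose first that $c_0$ comes from a proper full subgroup. If that subgroup is the product of $GSpin_7$ with a torus, only the pair $(\fso_7,8)$ occurs. Otherwise, for $k=1,2,3$ respectively, the constituents of $8\otimes2$ are of the types
\[
(\fsp_4\oplus\fsl_2,\ 4\otimes2),\qquad(\fsl_2^3,\ 2\otimes2\otimes2),\qquad(\fsl_4\oplus\fsl_2,\ 4\otimes2).
\]
All of these are Langlands pairs, and \eqref{use} applies.

Suppose now that $c_0$ is stable, and let $c$ be its image in $GSpin_8\times GL_2$. Our $\Lf$-function is that of $c$, for a half-spin representation tensored with $\C^2$. By triality this is a Langlands pair, so we are done if $c$ is quasi-automorphic.

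If it is not, Theorem \ref{twisted} shows that $c$ comes from the centralizer of type $\fso_5\oplus\fso_3\oplus\fsl_2$. There the representation restricts to $4\otimes2\otimes2$, which is continuable by part (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}(4)]
By Lemma \ref{onegroup}, we may take a quasi-automorphic family $c_0$ in $GSpin_9$.

Suppose first that $c_0$ comes from a proper full subgroup. For $k=1,2,3,4$ respectively, the constituents of $16$ are of the types
\[
(\fso_7,8),\qquad(\fsp_4\oplus\fsl_2,\ 4\otimes2),\qquad(\fsl_4\oplus\fsl_2,\ 4\otimes2),\qquad(\fso_8,8).
\]
These are Langlands pairs.

Otherwise $c_0$ is stable. Let $c$ be its image in $GSpin_{10}$. Our $\Lf$-function is a half-spin $\Lf$-function of $c$. If $c$ is quasi-automorphic, we use the Langlands pair $(\fso_{10},16)$.

If it is not, then by Theorem \ref{twisted} it comes from a centralizer of type $\fso_7\oplus\fso_3$ or $\fso_5\oplus\fso_5$. The half-spin representation restricts to $8\otimes2$ or to $4\otimes4$. These are continuable by parts (3) and (2).
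\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Application: Poles and Representations of Classical Origin}\label{sec:poles}

For $G_2$, a pole of the standard $\Lf$-function can signal that the representation comes from a smaller group \cite{Se}. We prove a statement of this kind for $F_4$. In this section $S$ is any sufficiently large finite set of places.

\begin{Thm}\label{poles}
Let $\pi$ be an automorphic representation of a group of type $F_4$, and assume that $\pi$ is not of classical origin. Let $\chi$ be a unitary Hecke character.
\begin{enumerate}
\item The product $\Lf^S(s,\chi)\,\Lf^S(s,\pi,\chi,\st)$ has only finitely many poles in $\Real(s)>0$. In particular, $\Lf^S(s,\pi,\chi,\st)$ has only finitely many poles in $\Real(s)\ge1$.
\item If $\Lf^S(s,\pi,1,\st)$ is holomorphic at $s=2$, then it is holomorphic at $s=1$.
\item For every cuspidal representation $\tau$ of $GL_2(\A)$, the $\Lf$-function $\Lf^S(s,\pi\times\tau)$ of degree $52$ continues meromorphically.
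\end{enumerate}
\end{Thm}

\begin{proof}
By Theorem \ref{lift}, the image $c$ of $c(\pi)$ in $E_6(\C)$ is cuspidal. Let $Z(s)$ be the function in \eqref{factor}.

By Lemma \ref{central}, the pair $(c,\chi)$ gives a cuspidal representation of the Levi subgroup of type $E_6$ in the simply connected group $E_7$. The dual nilradical is irreducible, of dimension $27$. So in this case the function $D(s)$ from the proof of Lemma \ref{constant} equals $Z(s)/Z(s+1)$.

The poles of the global intertwining operator in $\Real(s)>0$ are simple, and they lie on a bounded horizontal segment \cite[IV.3.11]{MW95}. At any given point, the local sections can be chosen so that the local operators do not vanish there: take them supported in the open cell. Hence the poles of $D(s)$ in $\Real(s)>0$ are simple and lie on this segment. Since $D$ is meromorphic on $\C$, there are finitely many of them.

For large $N$, the function $Z(s+N)$ is holomorphic in $\Real(s)>0$, and
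\[
Z(s)=D(s)D(s+1)\cdots D(s+N-1)\,Z(s+N).
\]
This proves (1), since $\Lf^S(s,\chi)$ has no zeros in $\Real(s)\geq1$.

For (2), take $\chi=1$. The hypothesis says that $Z$ is holomorphic at $2$. So $Z(s)=D(s)Z(s+1)$ has at most a simple pole at $1$. That pole is already accounted for by the factor $\zeta_F^S(s)$ in \eqref{factor}.

For (3), apply Theorem \ref{langlands} to the pair $(\fe_6\oplus\fsl_2,\ 27\otimes2)$, and divide by $\Lf^S(s,\tau)$.
\end{proof}

\begin{Cor}
Suppose that $\pi$ is tempered at all places outside $S$, and that $\Lf^S(s,\pi,1,\st)$ has a pole at $s=1$. Then $\pi$ is of classical origin.
\end{Cor}

\begin{proof}
The Euler product converges absolutely for $\Real(s)>1$, so it is holomorphic at $s=2$. Now apply Theorem \ref{poles}(2).
\end{proof}

\end{document}
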